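\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\def \mbr {{\mathbb R}}
\def \mco {{\mathcal O}}
\def \mcd {{\mathcal D}}
\def \mcs {{\mathscr S}}
\def \mcw {{\mathscr W}}
\def \bfn {{\mathbf n}}
\def \Ric {\operatorname{Ric}}
\def \tr {\operatorname{tr}}
\def \eps {\epsilon}
\def \la {\lambda}
\def \p {\partial}
\def \ha {\frac{1}{2}}
\def \tilde {\widetilde}

\begin{document}
\title[The causal relation between two Cauchy surfaces]{On the causal relation between two Cauchy surfaces of a vacuum spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider solutions of the vacuum Einstein equations in the region between two Cauchy surfaces. We show that two solutions which agree outside a compact set are isometric if they induce the same causal relation between the surfaces, or the same scattering relation for light rays. No smallness, symmetry, analyticity or convexity is assumed, and light rays may have conjugate points.
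\end{abstract}
\maketitle

\section{Introduction}
Let $(\tilde M,g)$ be a smooth, connected, globally hyperbolic spacetime of dimension $n+1$, $n\geq 3$, which solves the vacuum Einstein equations
\begin{equation}\label{eq-ein}
\Ric(g)=\Lambda g
\end{equation}
for a fixed constant $\Lambda$. Let $S_0$ and $S_1\subset I^+(S_0)$ be smooth space-like Cauchy surfaces. We call $M=J^+(S_0)\cap J^-(S_1)$ a \emph{vacuum slab}, and we write $x\leq y$ if $y\in J^+(x)$. Think of the points of $S_0$ as sources and of the points of $S_1$ as observers. The restriction of $\leq$ to $S_0\times S_1$ records which sources can send a signal to which observers. We ask whether this determines $(M,g)$.

Let $M'\subset(\tilde M',g')$ be another vacuum slab, bounded by $S_0'$ and $S_1'$. A \emph{causal isomorphism} is a bijection $\Phi:\p M\to\p M'$ such that $\Phi(S_i)=S_i'$ and
\[
x\leq y\iff \Phi(x)\leq\Phi(y),\qquad x\in S_0,\ y\in S_1.
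\]
It is not assumed to be continuous. A local isometry from a relatively open set $W\subset M$ to $\tilde M'$ is called \emph{admissible} if it preserves the time orientation and equals $\Phi$ on $W\cap\p M$. We prove

\begin{theorem}\label{thm-main}
Let $M,M'$ be vacuum slabs with non-compact Cauchy surfaces, and let $\Phi:\p M\to\p M'$ be a causal isomorphism. Suppose that there is an admissible local isometry on the complement of a compact subset of $M$. Then $\Phi$ extends to an isometry of $M$ onto $M'$.
\end{theorem}

Inside the compact set, the two metrics and the two topologies are arbitrary. The gluing constructions in \cite{Co,CD} provide many non-isometric solutions which agree outside a compact set. The conclusion includes the conformal factor, although the data are conformally invariant.

Next, consider the scattering of light. By a light ray we mean a null geodesic $\gamma:[0,1]\to M$ from $S_0$ to $S_1$. Restricting $\dot\gamma^\flat$ to the tangent spaces of $S_0$ and $S_1$ gives the initial and final covectors of $\gamma$. The \emph{scattering relation} $\mcs:S^*S_0\to S^*S_1$ is the map of cosphere bundles which sends the first to the second.

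\begin{cor}\label{cor-scat}
Let $M,M'$ be vacuum slabs with non-compact Cauchy surfaces. Let $\Phi:\p M\to\p M'$ be a diffeomorphism with $\Phi(S_i)=S_i'$ whose lift to the cosphere bundles intertwines $\mcs$ and $\mcs'$. If there is an admissible local isometry outside a compact set, then $\Phi$ extends to an isometry of $M$ onto $M'$.
\end{cor}

Both results come from the following theorem, which also allows compact Cauchy surfaces. Here and below, $J^\pm$ and $I^\pm$ are taken inside the slab.

\begin{theorem}\label{thm-cone}
Let $\Phi:\p M\to\p M'$ be a causal isomorphism between vacuum slabs, and assume that $J^+(x)\cap S_1\neq S_1$ for all $x\in S_0$. Suppose that for one point $x_*\in S_0$ there is an admissible local isometry on a neighborhood of $J^+(x_*)$. Then $\Phi$ extends to an isometry of $M$ onto $M'$.
\end{theorem}

After time reversal, this says that the past of one observer and the causal relation together determine the spacetime beyond the horizon of that observer. Examples in Section \ref{sec-causal} show that neither hypothesis of Theorem \ref{thm-cone} can be removed. Our results concern uniqueness only. We do not prove stability, and we do not treat metrics which merely have the same asymptotics at infinity.

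The causal order of a whole spacetime determines its conformal class, by the theorems of Hawking, King and McCarthy \cite{HKM} and Malament \cite{Ma}. The reconstructions in \cite{KLU,EH} use light cones whose vertices fill an open set. When the sources lie on a hypersurface, one faces the Lorentzian scattering rigidity problem, which Stefanov \cite{St1} formulates for space-like and time-like boundaries and states as open. Positive results are known for stationary metrics \cite{St1} and for analytic metrics \cite{St2,YZ}, with time-like boundaries. Between two Cauchy surfaces, the work we know of is on the linearized problem: see \cite{LOSU} for space-like singularities, \cite{VW,CW} for scalar waves, and \cite{Wa} for plane gravitational waves on Minkowski space. For smooth time-dependent metrics, Oksanen, Rakesh and Salo \cite{ORS1,ORS2} prove uniqueness when one metric is close to the Minkowski metric, but their data are boundary values of waves. To our knowledge, Corollary \ref{cor-scat} is the first scattering rigidity theorem between two Cauchy surfaces for smooth metrics without symmetry.

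The linearization of our problem is the light ray transform of two-tensors, which does not see time-like singularities. We get around this with the idea of Vasy and Wang \cite{VW}. They observed that when the unknown solves a wave equation, the transform yields an elliptic system for its Cauchy data, and that the two halves of the data can be separated by parity in the direction of the ray. We carry this out for the nonlinear equations \eqref{eq-ein}. The Raychaudhuri equation takes the place of their parametrix, and parity separates the first and second fundamental forms. In place of their Fourier slice and perturbation arguments, we absorb the error terms by Carleman estimates, in the manner of Bukhgeim and Klibanov \cite{BK}. At a point of a space-like boundary, a suitable weight always exists. A barrier argument then transports the resulting isometry along a light ray to the other boundary. This is why no convexity is needed.

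In Section \ref{sec-causal} we compare the causal and scattering relations. Section \ref{sec-gauge} fixes the gauge, and Section \ref{sec-diff} estimates the difference of two solutions. We continue isometries across interior points in Section \ref{sec-int} and across boundary points in Section \ref{sec-bdy}. The theorems are proved in Section \ref{sec-global}.

\section{The causal relation and the scattering relation}\label{sec-causal}
We use the following standard facts, see \cite[Chapters 10 and 14]{ON}. An inextendible causal curve in $\tilde M$ meets each $S_i$ exactly once. In particular, a causal geodesic contained in $M$ has limits at both ends. The relation $\leq$ is closed, the sets $J^\pm(K)$ are compact for compact $K\subset M$, and causally related points are joined by a causal geodesic. Finally, a causal curve from a space-like submanifold $P$ to a point $q$ can be deformed to a time-like curve from $P$ to $q$, unless it is a null geodesic normal to $P$ with no focal point before $q$. Hence $J^+(B)=B\cup I^+(B)$ for open $B\subset S_0$.

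A function $u$ is called \emph{eikonal} if $du\neq0$ and $g(du,du)$ is constant, and \emph{optical} if the constant is zero. In either case $\nabla^2u(\nabla u,\cdot)=0$, and the gradient lines of $u$ are geodesics.

\begin{proof}[Proof of Corollary \ref{cor-scat}, assuming Theorem \ref{thm-main}]
Chernov and Nemirovski \cite[Theorem 10.4]{CN} proved the following for globally hyperbolic spacetimes whose Cauchy surface has a non-compact universal cover. Two points are causally unrelated if and only if their skies (the Legendrian spheres of null geodesics through them) are disjoint and form a link Legendrian isotopic to a pair of distinct fibers of $S^*S_1$. The skies of $x\in S_0$ and $y\in S_1$ are $\mcs(S_x^*S_0)$ and $S_y^*S_1$. The lift of $\Phi$ is a fiber preserving contactomorphism which maps them to the skies of $\Phi(x)$ and $\Phi(y)$. So $\Phi$ is a causal isomorphism.
\end{proof}

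We give two examples. First, take a non-flat Kasner metric $-dt^2+\sum t^{2p_i}dx_i^2$ on $[t_0,t_1]\times\mbr^3$, $t_0>0$. Point reflections of $\mbr^3$ are isometries, so $(t_0,x)\leq(t_1,y)$ if and only if $(t_0,y)\leq(t_1,x)$. Thus exchanging $(t_0,x)$ with $(t_1,x)$ is a causal isomorphism onto the same slab with the opposite time orientation. It does not extend to an isometry, because the squared norm of the curvature is $ct^{-4}$ with $c\neq 0$. So some initial agreement of the metrics has to be assumed. Second, take a flat slab $[0,T]\times\mathbb T^n$ with $T$ larger than the diameter of the torus. Every point of $S_0$ precedes every point of $S_1$, and this remains true after a small deformation of $S_0$ away from $x_*$. So the assumption $J^+(x)\cap S_1\neq S_1$ cannot be dropped either.

We now extract some scattering information from the causal relation. Let $B\subset S_0$ be open, and suppose that $B$ is a smooth domain near $x\in\p B$. Let $\rho$ be an optical function near $x$ such that $\nabla\rho$ is past pointing and $\rho|_{S_0}$ is a defining function of $B$, positive in $B$. The light ray $\gamma$ from $x$ in the direction $-\nabla\rho$ is called the \emph{normal ray} of $B$ at $x$. Its initial covector is an outward conormal of $B$.

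\begin{lemma}\label{lm-normal}
\begin{enumerate}
\item The set $J^+(B)$ contains all points of $M$ near $x$ at which $\rho>0$. Every future pointing causal geodesic from $x$ other than $\gamma$ lies in $I^+(B)$, except for its initial point. Thus $J^+(x)\setminus\gamma\subset I^+(B)$.
\item Let $0<s\leq1$ and $\gamma(s)\notin I^+(B)$. There is a smooth function $G(a,b)$ near $(x,\gamma(s))$ in $S_0\times\tilde M$ such that $a\leq b$ if and only if $G(a,b)\leq0$, for $b\in M$. If $G(a,b)=0$, then $a$ and $b$ are joined by a unique null geodesic close to $\gamma|_{[0,s]}$, and its covectors at the two ends are $-d_aG$ and $d_bG$.
\end{enumerate}
\end{lemma}
\begin{proof}
A point near $x$ with $\rho>0$ is joined to $B$ by a gradient line of $\rho$. Also $d\rho(\theta)>0$ for every future pointing causal vector $\theta$ which is not parallel to $\nabla\rho$. This gives (1).

For (2), we first show that $\gamma(s)$ is not conjugate to $x$. Since $I^+(\p B)\subset I^+(B)$, there is no focal point of $\p B$ before $\gamma(s)$. So the index form $\mathcal I$ is positive semi-definite on the fields $X\perp\dot\gamma$ with $X(0)\in T_x\p B$ and $X(s)=0$, see \cite[Chapter 10]{ON}. If a Jacobi field $J$ vanishes at $0$ and $s$, then $J\perp\dot\gamma$ and $\mathcal I(J,X)=-g(\dot J(0),X(0))$. In particular $\mathcal I(J,J)=0$, so $\mathcal I(J,\cdot)=0$ by the Cauchy-Schwarz inequality. Then $\dot J(0)$ is orthogonal to $T_x\p B$ and to $\dot\gamma(0)$, hence parallel to $\dot\gamma(0)$. This forces $J=0$.

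Therefore nearby points $a,b$ are joined by a unique geodesic $\gamma_{ab}$, parametrized by $[0,1]$, which is close to $\gamma|_{[0,s]}$. As in \cite{St1}, put $G=\ha g(\dot\gamma_{ab},\dot\gamma_{ab})$. The first variation formula gives the statement on covectors, and $G\leq0$ implies $a\leq b$. Conversely, if $a\leq b$, some causal geodesic joins $a$ to $b$. As $(a,b)\to(x,\gamma(s))$, such geodesics subconverge to a causal geodesic from $x$ to $\gamma(s)$, which is $\gamma$ by (1). So they coincide with $\gamma_{ab}$ for $(a,b)$ close to $(x,\gamma(s))$.
\end{proof}

\begin{lemma}\label{lm-scat}
Suppose that $\gamma(1)\notin I^+(B)$ and that the causal isomorphism $\Phi$ maps a neighborhood of $x$ in $S_0$ diffeomorphically onto an open subset of $S_0'$. If a light ray close to $\gamma$ has initial covector $\xi$ and ends at $b$, then the light ray of $M'$ with initial covector $\Phi_*\xi$ ends at $\Phi(b)$.
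\end{lemma}
\begin{proof}
Let $a$ be the initial point of the ray, and let $B_b$ be the set of points near $x$ where $G(\cdot,b)>0$. This is a smooth domain near $a$ with outward conormal $\xi=-d_aG$. We have $a\leq b$ and $b\notin J^+(B_b)$. Hence $\Phi(a)\leq\Phi(b)$ and $\Phi(b)\notin J^+(\Phi(B_b))$. By Lemma \ref{lm-normal}(1) in $M'$, the point $\Phi(b)$ lies on the normal ray of $\Phi(B_b)$ at $\Phi(a)$.
\end{proof}

Both lemmas have time reversed versions for domains in $S_1$.

\section{The eikonal gauge}\label{sec-gauge}
The following notation is used throughout. Let $p\in M$ and let $V\subset\tilde M$ be a coordinate ball centered at $p$, which we shrink when necessary. Put $N=V\cap M$ and $S=V\cap\p M$. Let $t$ be a function on $V$ with time-like gradient and $t(p)=0$. If $p$ is an interior point, we take $N=V$. If $p\in\p M$, we choose $t$ so that $N=\{t\geq0\}$. Thus $t$ may increase towards the future or towards the past.

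A \emph{wedge} at $p$ is a set $\Omega=N\cap\{\rho>0\}$, where $\rho(p)=0$ and $d\rho\wedge dt\neq0$ at $p$. A vector $L$ at $p$ is \emph{inward} if $L\rho>0$ and, in the case $p\in\p M$, also $Lt>0$. Let $\Psi:\Omega\to\tilde M'$ be a local isometry. We call $\Psi$ \emph{regular} at $p$ if $\Psi(\exp_psL)$ has a limit as $s\downarrow0$ for some inward $L$. We say that $\Psi$ \emph{extends across} a point $z\in N\cap\{\rho=0\}$ if there is a local isometry on a neighborhood of $z$ in $N$ which agrees with $\Psi$ on the part of that neighborhood in $\Omega$. Recall that a local isometry on a connected set is determined by its $1$-jet at one point, so the germ of such an extension is unique.

\begin{lemma}\label{lm-eik}
Let $\Psi$ be regular at $p$. Then $\Psi$ extends to a diffeomorphism from a neighborhood of $p$ in $\tilde M$ onto a neighborhood of a point $p'\in\tilde M'$. If $u$ is eikonal for $g$ and $\nabla u(p)$ is inward, then there is an eikonal function $u'$ for $g'$ near $p'$ such that $u'\circ\Psi=u$ on $\Omega$ near $p$.
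\end{lemma}
\begin{proof}
The geodesic $\Psi(\exp_psL)$ has a limit, so it extends to $s=0$ as a geodesic. For small $\eps>0$ and $q=\exp_p\eps L$, the map $\exp_{\Psi(q)}\circ\, d\Psi_q\circ\exp_q^{-1}$ is therefore a diffeomorphism near $p$. If $z\in\Omega$ is close to $p$, the geodesic from $z$ to $q$ stays in $\Omega$, because $\rho$ (and $t$, if $p\in\p M$) increases along it. So the map equals $\Psi$ at $z$.

Using this map, regard $g'$ as a metric on $V$ which equals $g$ on $\Omega$. Let $\Theta_s,\Theta_s'$ be the geodesic flows of $g,g'$ on $T^*V$, and let $\pi:T^*V\to V$ be the projection. For small $\eps>0$, define near $p$
\[
\beta=\Theta'_{-\eps}\circ\Theta_\eps\circ du.
\]
Gradient lines of $u$ from points of $\Omega$ near $p$ stay in $\Omega$, so $\beta=du$ at these points. Hence $\pi\circ\beta$ has differential equal to the identity at $p$. The flow $\Theta_s$ preserves the restriction of the canonical one-form to each level set of $g(\xi,\xi)$, and likewise for $\Theta_s'$. The metrics agree near $\exp_p\eps\nabla u(p)$. It follows that $g'(\beta,\beta)$ equals the constant $g(du,du)$ and that $\beta$ pulls the canonical one-form back to $du$. This means that $u'=u\circ(\pi\circ\beta)^{-1}$ satisfies $du'(\pi\circ\beta)=\beta$, so $u'$ has the required properties.
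\end{proof}

Choose eikonal functions $u_0,\dots,u_n$ whose gradients at $p$ are inward and linearly independent. Then
\begin{equation}\label{eq-gauge}
F=(u_0',\dots,u_n')^{-1}\circ(u_0,\dots,u_n)
\end{equation}
is a diffeomorphism near $p$ which extends $\Psi$. Working in the \emph{eikonal gauge} means replacing $g'$ by $F^*g'$ and every $u'$ by $u'\circ F$. A gauge of this kind is used in \cite{ORS1,ORS2}.

\begin{lemma}\label{lm-gauge}
If $\Psi$ extends across a point $z\in N\cap\{\rho=0\}$ close to $p$, then the extension equals $F$ near $z$. In particular $F^*g'=g$ near $z$ in $N$.
\end{lemma}
\begin{proof}
Let $\hat\Psi$ be the extension. The functions $u_j$ and $u_j'\circ\hat\Psi$ are eikonal for $g$ and agree on $\Omega$. So they agree along the gradient lines of $u_j$ which meet $\Omega$. These lines cover a neighborhood of $z$ in $N$.
\end{proof}

\section{Estimates for the difference of two solutions}\label{sec-diff}
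Let $g,g'$ be solutions of \eqref{eq-ein} on $V$. For $0\leq j\leq m$, where $m\geq n$, let $u_j$ and $u_j'$ be eikonal for $g$ and $g'$ respectively. We assume that $u_j=u_j'$ for $j\leq n$ and that these $n+1$ functions form a coordinate system. Primes refer to $g'$. Write $L_j=\nabla u_j$, $H_j=\nabla^2u_j$ and $\square=g^{ab}\nabla_a\nabla_b$, and set
\begin{gather*}
h=g'-g,\qquad Y=\Gamma'-\Gamma,\qquad T=R'-R,\\
w_j=u_j'-u_j,\qquad A_j=H_j'-H_j,\qquad \psi_j=\square'u_j'-\square u_j.
\end{gather*}
Here $\Gamma$ is the connection and $R$ is the covariant Riemann tensor. We write $w,A,\psi$ for the collections over all $j$, and we put $E=(T,A,h,\p w)$. The notation $X=\mco(X_1,X_2,\dots)$ means that the components of $X$ are linear combinations of those of $X_1,X_2,\dots$ with smooth coefficients. Such a relation may be differentiated.

\begin{lemma}\label{lm-eqs}
For each $j$, we have
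\begin{gather}
Y=\mco(A),\qquad \p h=\mco(h,A),\qquad \p^2w=\mco(A,\p w),\label{eq-low}\\
\p_aA_{j,bc}-\p_bA_{j,ac}=\mco(E),\qquad L_j^aA_{j,ab}=\mco(h,\p w),\label{eq-cod}\\
L_jA_j=\mco(E),\qquad \square T=\mco(T,\p T,A,\p A,h),\label{eq-wave}
\end{gather}
where $L_j$ and $\square$ act on components.
\end{lemma}
\begin{proof}
We have $A_{j,ab}=\nabla_a\nabla_bw_j-Y^c_{ab}\p_cu_j'$. Since $w_j=0$ for $j\leq n$, this gives $Y=\mco(A)$ and then the formula for $\p^2w$. From $\nabla'g'=\nabla g=0$ we get $\nabla h=\mco(Y)$. This proves \eqref{eq-low}.

The Ricci identity expresses $\nabla_aH_{j,bc}-\nabla_bH_{j,ac}$ as a contraction of $R$ with $L_j$, and we know that $H_j(L_j,\cdot)=0$. Subtracting these identities from their primed versions gives \eqref{eq-cod}, because $L_j'-L_j=\mco(h,\p w)$. Contracting the first formula in \eqref{eq-cod} with $L_j^a$ and using the second gives $L_jA_j=\mco(E)$.

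Finally, \eqref{eq-ein} and the Bianchi identity imply
\begin{equation}\label{eq-bianchi}
\nabla_{[a}R_{bc]de}=0,\qquad\nabla^aR_{abcd}=0.
\end{equation}
Taking the divergence of the first equation shows that $\nabla^a\nabla_aR$ is a universal quadratic expression in $R$. Subtraction gives $\square T=\mco(T,\p T,Y,\p Y,h)$.
\end{proof}

We call a function $\phi$ \emph{null-convex} at $p$ if, at that point, $g(d\phi,d\phi)\neq0$ and $\nabla^2\phi(\theta,\theta)>0$ for all non-zero null vectors $\theta$ with $d\phi(\theta)=0$. Let $Z$ be the support of $(h,w)$ in $N$. In the rest of this section we assume:
\begin{enumerate}
\item[(A1)] $\phi$ is null-convex at $p$, $\phi(p)=0$, and $\phi\leq0$ on $Z$ near $p$;
\item[(A2)] $L_j\phi>0$ at $p$ for all $j$, and also $L_jt>0$ at $p$ if $p\in\p M$.
\end{enumerate}

For large $\la$, the form $\nabla^2\phi+\la\,d\phi\otimes d\phi$ is positive on all non-zero null vectors at $p$. By Finsler's lemma on pairs of quadratic forms, it becomes positive definite after subtracting a multiple $\mu g$. Keeping $\mu$ fixed, we increase $\la$ and then choose $\eps>0$ small, so that $\varphi=\la^{-1}(e^{\la\phi}-1)-\eps|z|^2$ satisfies
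\begin{equation}\label{eq-pseudo}
\nabla^2\varphi-\mu g>0,\qquad(\nabla^2\varphi+\mu g)(\nabla\varphi,\nabla\varphi)>0,\qquad L_j\varphi>0
\end{equation}
on $\overline V$, after shrinking $V$. Here $z$ denotes the coordinates centered at $p$. Note that $\varphi\leq-\eps|z|^2$ on $Z$. For $\tau\geq1$, define
\[
\|f\|_k=\sum_{i\leq k}\tau^{k-i}\|e^{\tau\varphi}\p^if\|_{L^2(N)},\qquad
[f]_k=\sum_{i\leq k}\tau^{k-i}\|e^{\tau\varphi}\p^if\|_{L^2(S)}.
\]
We write $|f|_k$ for the second norm with only derivatives tangent to $S$. A change of coordinates gives equivalent norms, uniformly in $\tau$. Also $\|f\|_k\leq\tau^{-1}\|f\|_{k+1}$, and likewise for the other two norms. If $p$ is an interior point, the boundary norms are zero.

The next lemma is standard, see \cite[Chapter 28]{Ho}. We give the proof because the boundary terms matter.

\begin{lemma}\label{lm-carl}
For $f\in C_0^\infty(V)$ and large $\tau$,
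\begin{align}
\tau\|f\|_k+\tau^{1/2}[f]_k&\leq C\|L_jf\|_k,\label{eq-transp}\\
\|f\|_{k+1}+\tau^{1/2}[f]_k&\leq C\|\p f\|_k,\label{eq-poin}\\
\|f\|_1&\leq C\tau^{-1/2}\|\square f\|_0+C[f]_1.\label{eq-carl}
\end{align}
\end{lemma}
\begin{proof}
Integrate the divergence of $e^{2\tau\varphi}f^2L_j$ over $N$. Since $L_j\varphi>0$ and $L_j$ points into $N$ along $S$, we get $\tau\|f\|_0^2+[f]_0^2\leq C\|f\|_0\|L_jf\|_0$. This is \eqref{eq-transp} for $k=0$. Applying it to derivatives of $f$ and absorbing the commutators gives the general case, and \eqref{eq-poin} follows.

For \eqref{eq-carl}, put $v=e^{\tau\varphi}f$ and write $e^{\tau\varphi}\square f=P_1v+P_2v-2\mu\tau v$, where
\[
P_1v=\square v+\tau^2g(d\varphi,d\varphi)v,\qquad P_2v=-2\tau g(d\varphi,dv)-\tau(\square\varphi-2\mu)v.
\]
The product rule gives
\begin{multline*}
P_1v\,P_2v=2\tau(\nabla^2\varphi-\mu g)(\nabla v,\nabla v)+2\tau^3(\nabla^2\varphi+\mu g)(\nabla\varphi,\nabla\varphi)v^2\\
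+O(\tau|v||\p v|)+\operatorname{div}X,
\end{multline*}
with $|X|\leq C(\tau|\p v|^2+\tau^3v^2)$. Now integrate over $N$, use \eqref{eq-pseudo} and $2P_1v\,P_2v\leq(P_1v+P_2v)^2$, and absorb the lower order terms.
\end{proof}

Once $V$ is fixed, choose $\chi\in C_0^\infty(V)$ equal to $1$ near $p$. There is $\delta>0$ such that $\varphi\leq-\delta$ on $Z\cap\operatorname{supp}(1-\chi)$. We write $a\lesssim b$ if $a\leq Cb+C\tau^Ce^{-\delta\tau}$ for large $\tau$. All the differences defined above vanish on $N\setminus Z$. So any estimate proved for compactly supported functions applies to them in the sense of $\lesssim$, and we do not display $\chi$ again.

\begin{lemma}\label{lm-bulk}
We have $\|h\|_2+\|w\|_3\lesssim\|A\|_1\lesssim\tau^{-1}\|T\|_1$ and $\|T\|_1\lesssim[T]_1$.
\end{lemma}
\begin{proof}
By \eqref{eq-poin} and \eqref{eq-low},
\[
\|h\|_2+\|w\|_3\lesssim\|\p h\|_1+\|\p^2w\|_1\lesssim\|A\|_1+\|h\|_1+\|w\|_2,
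\]
and the last two terms can be absorbed. Hence $\|E\|_1\lesssim\|T\|_1+\|A\|_1$. By \eqref{eq-transp} and \eqref{eq-wave}, $\tau\|A\|_1\lesssim\|E\|_1$, so $\tau\|A\|_1\lesssim\|T\|_1$. Now \eqref{eq-wave} gives $\|\square T\|_0\lesssim\|T\|_1$, and we conclude by \eqref{eq-carl}.
\end{proof}

In particular, if $\|T\|_1\lesssim0$, then $\|h\|_0+\|w\|_0\lesssim0$. Letting $\tau\to\infty$, we find that $h$ and $w$ vanish on $N\cap\{\varphi>-\delta\}$. Thus
\begin{equation}\label{eq-goal}
\|T\|_1\lesssim0\quad\Longrightarrow\quad p\notin Z.
\end{equation}

\section{The local determination: interior points}\label{sec-int}
At an interior point we have $[T]_1=0$. So Lemma \ref{lm-bulk} and \eqref{eq-goal} give

\begin{prop}\label{prop-ucp}
If $p$ is an interior point and (A1), (A2) hold, then $p\notin Z$.
\end{prop}

This is a version of unique continuation for the vacuum equations. The method of coupling wave and transport estimates is that of Alexakis \cite{Al} and Ionescu and Klainerman \cite{IK}. We use it to show that an isometry which is known on one side of a null hypersurface spreads along a generator. The argument is modeled on Hopf's boundary point lemma.

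Let $\Omega=N\cap\{\rho>0\}$ be a wedge at $p$ with $\rho$ optical. Let $\gamma(s)$ be the gradient line of $\rho$ through $p=\gamma(0)$, affinely parametrized so that $t$ increases with $s$.

\begin{prop}\label{prop-hopf}
Let $\Psi:\Omega\to\tilde M'$ be a local isometry which extends across every point of $N\cap\{\rho=0\}$, except possibly the points $\gamma(s)$ with $s\leq0$. Assume that the image $\gamma'(s)$ of $\gamma(s)$ under these extensions has a limit as $s\downarrow0$.
\begin{enumerate}
\item If $p$ is an interior point, then $\Psi$ extends across $p$.
\item If $p\in\p M$, then for some $c>0$, and near $p$, $\Psi$ extends to a local isometry on the wedge $N\cap\{\rho+ct>0\}$. The extension is regular at $p$, and $\dot\gamma(0)$ is inward for this wedge.
\end{enumerate}
\end{prop}
\begin{proof}
{\bf Step 1:} We fix the gauge. The extensions are locally compatible, so $\gamma'$ is a geodesic, and it extends to $s=0$. Let $L(s)$ be a parallel field along $\gamma$ with $L(0)$ inward. Its image $L'(s)$ is parallel along $\gamma'$ and also extends to $s=0$. For small $r,s>0$ we have $\Psi(\exp_{\gamma(s)}rL(s))=\exp_{\gamma'(s)}rL'(s)$. Letting $s\to0$ shows that $\Psi$ is regular at $p$.

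We pass to the eikonal gauge, with $m=n$, and shrink $V$ so that $L_j\rho>0$ on $\overline V$. By Lemma \ref{lm-gauge},
\begin{equation}\label{eq-touch}
Z\subset\{\rho\leq0\},\qquad Z\cap\{\rho=0\}\subset\gamma\cap\{t\leq0\}.
\end{equation}

{\bf Step 2:} We construct a barrier. Choose coordinates $(t,\rho,\omega)$ in which $\gamma=\{\rho=0,\ \omega=0\}$. For small $r>0$, consider the box
\[
D=\{t_1\leq t\leq r,\ |\rho|\leq r,\ |\omega|\leq r\},
\]
where $t_1=-r$ in case (1) and $t_1=0$ in case (2). Put $\phi=\rho+\eps(e^{\la t}-e^{\la t_1})$.

Let $\theta$ be a null vector with $dt(\theta)=1$, and let $\ell$ be the multiple of $\nabla\rho$ with $dt(\ell)=1$. Then $\theta-\ell$ is tangent to a level set of $t$, on which $g$ is positive definite, and $g(\theta-\ell,\theta-\ell)=-2g(\theta,\ell)$. Since $\nabla^2\rho(\ell,\cdot)=0$, we obtain
\[
|\nabla^2\rho(\theta,\theta)|=|\nabla^2\rho(\theta-\ell,\theta-\ell)|\leq C|d\rho(\theta)|.
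\]
If $d\phi(\theta)=0$, then $|d\rho(\theta)|=\eps\la e^{\la t}$, and so $\nabla^2\phi(\theta,\theta)\geq\eps\la e^{\la t}(\la-C)$ with $C$ independent of $\eps$ and $\la$. Fix $\la>C$. For small $\eps>0$ we also have $L_j\phi>0$ on $D$, and $g(d\phi,d\phi)\neq0$ because $g(d\rho,dt)\neq0$. Thus $\phi$ is null-convex throughout $D$.

{\bf Step 3:} On the face $t=t_1$ of $D$, we have $\phi=\rho\leq0$ at points of $Z$. On the other faces, \eqref{eq-touch} shows that $\rho$ is bounded above on $Z$ by a negative constant. So $\phi\leq0$ on $Z\cap\p D$ for small $\eps$. If $\phi$ had a positive maximum on $Z\cap D$, it would be attained at an interior point $q$ of $D$. Proposition \ref{prop-ucp}, applied at $q$ to $\phi-\phi(q)$, would give $q\notin Z$. Therefore $Z\cap D\subset\{\phi\leq0\}$, and the map $F$ in \eqref{eq-gauge} is a local isometry on $D\cap\{\phi>0\}$. In case (1) we have $\phi(p)>0$. In case (2) we have $\phi\geq\rho+\eps\la t$, so we can take $c=\eps\la$.
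\end{proof}

\section{The local determination: boundary points}\label{sec-bdy}
Let $p\in\p M$ and let $\Omega=N\cap\{\rho>0\}$ be a wedge at $p$. Let $\Psi:\Omega\to\tilde M'$ be a local isometry which is regular at $p$ and equals $\Phi$ on $\Omega\cap S$. Suppose that $L$ is an inward null vector at $p$. For a null vector $\theta$ close to $L$ and based at a point $a\in S$, put $\sigma_\theta(s)=\exp_as\theta$. Fix $s_0>0$ so small that $\rho$ and $t$ have positive derivatives along $\sigma_L([0,s_0])\subset N$. Let $\sigma'_\theta$ be the maximal geodesic of $\tilde M'$ which coincides with $\Psi\circ\sigma_\theta$ near $s_0$.

\begin{prop}\label{prop-corner}
Suppose that $\sigma_\theta'$ passes through $\Phi(a)$ for all $\theta$ close to $L$. Then $\Psi$ extends across $p$, and the extension equals $\Phi$ on $S$ near $p$.
\end{prop}

We begin with the choice of the weight and of the optical functions. Let
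\[
\phi=\rho-\eps t+\la t^2.
\]
For small $\eps>0$, we have $L\phi>0$ and $g(d\phi,d\phi)\neq0$ at $p$. For large $\la$, the Hessian of $\phi$ at $p$ is positive on all non-zero null vectors, since $dt$ does not vanish on them. Moreover, $\phi\leq0$ on $N\setminus\Omega$ near $p$, and $d\phi$ does not vanish on $T_pS$.

Let $\bar g$ be the induced metric on $S$, let $\bfn$ be the unit normal pointing into $N$, and put $k(X_1,X_2)=g(\nabla_{X_1}\bfn,X_2)$. The null vectors at $p$ which point into $N$ are the positive multiples of $\bfn+\nu$, where $\nu$ is a unit vector in $T_pS$. Let $Q_2$ and $Q_3$ be a quadratic and a cubic form on $T_pS$. If $Q_2-Q_3$ vanishes on a non-empty open subset of the unit sphere, then it vanishes on the whole sphere by analyticity, and $Q_2=Q_3=0$ by parity. Since these forms lie in a finite dimensional space, there are null vectors $L_j=a_j(\bfn+\nu_j)$, $0\leq j\leq m$, arbitrarily close to $L$, such that
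\begin{equation}\label{eq-det}
(Q_2,Q_3)\longmapsto\big(Q_2(\nu_j)-Q_3(\nu_j)\big)_{0\leq j\leq m}\quad\text{is injective}.
\end{equation}
We may assume that $L_0,\dots,L_n$ form a basis. Choose optical functions $u_j$ with these gradients at $p$, and let $u_j'$ and $p'$ be given by Lemma \ref{lm-eik}.

The point $p'$ is a limit of points of $\Phi(\Omega\cap S)$. So it lies on the component $S'$ of $\p M'$ which contains $\Phi(S)$. Each $\sigma_\theta'$ crosses $S'$ once and transversally. Thus the hypothesis gives $\Phi(a)=\sigma'_\theta(s(\theta))$, where $s(\theta)$ is smooth and vanishes when $\theta$ is based at $p$. For $\theta=\nabla u_j(a)$ with $a$ close to $p$, the geodesics $\sigma_\theta$ and $\sigma'_\theta$ are gradient lines of $u_j$ and $u_j'$. These functions are constant along their gradient lines, and $u_j'\circ\Psi=u_j$ on $\Omega$. Hence
\[
u_j'(\Phi(a))=u_j(a),\qquad 0\leq j\leq m.
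\]
It follows that the map $F$ in \eqref{eq-gauge} equals $\Phi$ on $S$ near $p$. In the eikonal gauge we are therefore in the setting of Section \ref{sec-diff}, assumptions (A1) and (A2) hold, $g'=g$ at $p$, and
\begin{equation}\label{eq-data}
w_j=0\quad\text{on }S,\qquad 0\leq j\leq m.
\end{equation}
To first order, the eikonal equations give $2L_jw_j=h(L_j,L_j)$. So \eqref{eq-data} is the nonlinear form of the statement that the light ray transform of $h$ vanishes.

We need three estimates. The first shows that the differences $\psi_j$ of the null expansions are small on $S$. It uses the gain of regularity which comes from combining the Raychaudhuri and Codazzi equations, familiar from \cite{CK,KR}.

\begin{lemma}\label{lm-ray}
We have $[\psi]_2\lesssim\tau^{-1/2}\|T\|_1$.
\end{lemma}
\begin{proof}
Fix $j$ and drop it from the notation, so that now $L=\nabla u_j$. Complete $u|_S$ to a coordinate system $(u,\omega^1,\dots,\omega^{n-1})$ on $S$. Extend these functions to be constant along $L$, and let $s$ be the flow parameter of $L$ from $S$. Then $N=\{s\geq0\}$, $L=\p_s$ and $g^{ua}=\delta^a_s$. Greek indices refer to $\omega$. The block $g^{\alpha\beta}$ is positive definite, because the $d\omega^\alpha$ are orthogonal to the null covector $du$ and independent of it. Write $A_\perp=(A_{\alpha\beta})$.

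By \eqref{eq-cod}, we have $H_{sa}=0$ and $H'_{sa}=A_{sa}=\mco(h,\p w)$. In a contraction with $g^{ab}$, the index $u$ is always paired with $s$. Therefore
\begin{equation}\label{eq-trace}
\psi=g^{\alpha\beta}A_{\alpha\beta}+\mco(h,\p w).
\end{equation}
Since $\Ric(L,L)=0$, the Raychaudhuri equation reads $L\square u=-g^{ac}g^{bd}H_{ab}H_{cd}$. Subtracting it from the primed equation, and using the same pairing of indices, we get
\begin{equation}\label{eq-ray}
L\psi=-g^{ac}g^{bd}(H+H')_{ab}A_{cd}+\mco(h,\p w)=\mco(A_\perp,h,\p w).
\end{equation}

Next we estimate $A_\perp$. Fix a coordinate index $a$ and put $X_\beta=A_{a\beta}$. By \eqref{eq-cod},
\begin{equation}\label{eq-swap}
\p_\alpha X_\beta=\p_aA_{\alpha\beta}+\mco(E).
\end{equation}
The symmetry of $A$, together with \eqref{eq-trace} and \eqref{eq-low}, gives
\[
\p_\alpha X_\beta-\p_\beta X_\alpha=\mco(E),\qquad g^{\alpha\beta}\p_\alpha X_\beta=\p_a\psi+\mco(E).
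\]
On each surface where $s$ and $u$ are constant, a compactly supported one-form $\xi$ satisfies
\[
\|\p_\omega\xi\|_{L^2}\leq C\big(\|\p_\alpha\xi_\beta-\p_\beta\xi_\alpha\|_{L^2}+\|g^{\alpha\beta}\p_\alpha\xi_\beta\|_{L^2}+\|\xi\|_{L^2}\big),
\]
by integration by parts. Apply this to $e^{\tau\varphi}X$ and $e^{\tau\varphi}\p X$, and integrate over $s\geq 0$ and $u$. The result is
\[
\|\p_\omega X\|_1\lesssim\|\psi\|_2+\|E\|_1+\tau\|A\|_1.
\]
By Lemma \ref{lm-bulk}, the last two terms are $\lesssim\|T\|_1$. As $a$ is arbitrary, \eqref{eq-poin} and \eqref{eq-swap} give
\[
\|A_\perp\|_2\lesssim\|\p A_\perp\|_1\lesssim\|\psi\|_2+\|T\|_1.
\]
Finally, \eqref{eq-transp}, \eqref{eq-ray} and Lemma \ref{lm-bulk} yield
\[
\tau\|\psi\|_2+\tau^{1/2}[\psi]_2\lesssim\|A_\perp\|_2+\|h\|_2+\|w\|_3\lesssim\|\psi\|_2+\|T\|_1,
\]
and the term $\|\psi\|_2$ can be absorbed.
\end{proof}

The second estimate is the ellipticity for the Cauchy data, and it corresponds to \cite[Section 7]{VW}. Put $\bar h=\bar g'-\bar g$ and $\kappa=k'-k$.

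\begin{lemma}\label{lm-ell}
We have $|\bar h|_3+|\kappa|_2\lesssim|\psi|_2$.
\end{lemma}
\begin{proof}
Let $u$ be one of the $u_j$. Write $f=u|_S$, $a=|df|_{\bar g}$ and $\nu=\bar\nabla f/a$, so that $\nabla u=a(\bfn+\nu)$ on $S$. The restriction of $H$ to $TS$ is $\bar\nabla^2f+ak$. Since $H(\bfn+\nu,\cdot)=0$, we have $H(\nu,\nu)=H(\bfn,\bfn)$, and thus
\[
\square u=(\bar g^{il}-\nu^i\nu^l)(\bar\nabla_i\bar\nabla_lf+ak_{il})\quad\text{on }S.
\]
By \eqref{eq-data}, the primed formula holds with the same $f$. Let $\bar Y$ be the difference of the connections of $\bar g'$ and $\bar g$. Subtraction gives
\[
a_j^{-1}\psi_j=Q_2(\nu_j)-Q_3(\nu_j)+\mco(\bar h)\quad\text{on }S,
\]
where
\[
Q_2(\nu)=|\nu|^2\tr\kappa-\kappa(\nu,\nu),\qquad Q_3(\nu)=(|\nu|^2\bar g^{il}-\nu^i\nu^l)\bar Y^r_{il}\nu_r.
\]
Near $p$, the map \eqref{eq-det} has a left inverse which depends smoothly on the base point. So the coefficients of $Q_2$ and $Q_3$ are $\mco(\psi,\bar h)$. The trace of $Q_2$ is $(n-1)\tr\kappa$, hence $\kappa=\mco(\psi,\bar h)$. Also $2Q_3=\mcd\bar h+\mco(\bar h)$, where $\mcd$ is the first order operator obtained by substituting $\p$ for $\zeta$ in
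\[
(\mcd(\zeta)b)(\nu)=|\nu|^2\big(2b(\zeta,\nu)-\langle\zeta,\nu\rangle\tr b\big)-\langle\zeta,\nu\rangle b(\nu,\nu).
\]

We claim that $\mcd(\zeta)$ is injective on complex symmetric tensors for every complex $\zeta\neq0$. The polynomial $|\nu|^2=\sum\nu_i^2$ is irreducible because $n\geq3$. So $\mcd(\zeta)b=0$ implies that it divides $b(\nu,\nu)$, that is, $b=c\bar g$. Then $(\mcd(\zeta)b)(\nu)=c(1-n)\langle\zeta,\nu\rangle|\nu|^2$, and $c=0$.

The operator $e^{\tau\varphi}\mcd e^{-\tau\varphi}$, with coefficients frozen at $p$, has symbol $\mcd(i\xi-\tau\,d\varphi|_{T_pS})$. As $d\varphi|_{T_pS}\neq0$, the claim shows that this symbol is bounded below by a positive multiple of $|\xi|+\tau$. By Plancherel's theorem, $|b|_1\leq C|\mcd b|_0$ for compactly supported $b$, provided $V$ is small enough to absorb the variation of the coefficients. Applying this to derivatives of $b$ gives $|b|_3\leq C|\mcd b|_2$ for large $\tau$. Altogether,
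\[
|\bar h|_3+|\kappa|_2\lesssim|\psi|_2+|\bar h|_2,
\]
and the last term can be absorbed.
\end{proof}

\begin{lemma}\label{lm-gauss}
We have $[T]_1\lesssim|\bar h|_3+|\kappa|_2+[h]_1$.
\end{lemma}
\begin{proof}
Use coordinates $(t,x^1,\dots,x^n)$. Along $S$, the Gauss and Codazzi equations and \eqref{eq-ein} express all components of $R$ in the frame $(\bfn,\p_{x^i})$ as universal functions of the $2$-jet of $\bar g$ and the $1$-jet of $k$. Since $\bfn'-\bfn=\mco(h)$, we obtain
\[
|T|_1\lesssim|\bar h|_3+|\kappa|_2+|h|_1.
\]
Next, subtract \eqref{eq-bianchi} from its primed version. The first equation gives $\p_tT_{ilde}=\mco(\p_xT,T,Y)$ for spatial $i,l$. Since $g^{tt}\neq0$, the second then gives $\p_tT_{tlde}=\mco(\p_xT,T,Y,h)$. As $Y=\mco(h,\p h)$, it follows that $[T]_1\lesssim|T|_1+[h]_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-corner}]
By \eqref{eq-poin} and Lemma \ref{lm-bulk}, we have $[h]_1\lesssim\tau^{-1/2}\|h\|_2\lesssim\tau^{-3/2}\|T\|_1$. Using Lemmas \ref{lm-bulk}, \ref{lm-gauss}, \ref{lm-ell} and \ref{lm-ray} in this order, we get
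\[
\|T\|_1\lesssim[T]_1\lesssim|\psi|_2+[h]_1\lesssim\tau^{-1/2}\|T\|_1.
\]
Hence $\|T\|_1\lesssim0$, and $p\notin Z$ by \eqref{eq-goal}. So $F$ is an isometry near $p$ in $N$. It extends $\Psi$ and equals $\Phi$ on $S$.
\end{proof}

\section{The global determination}\label{sec-global}
\begin{proof}[Proof of Theorem \ref{thm-cone}]
We proceed in four steps.

{\bf Step 1:} We define the region where the isometry is known. Consider the relatively open sets $W\subset M$ with $J^+(W)=W$ which carry an admissible local isometry. Two such isometries agree on the intersection of their domains. Indeed, every point of the intersection is joined to $S_1$ within it. On $S_1$ both maps equal $\Phi$ and preserve the future unit normal, so they have the same $1$-jet. Hence there is a largest such set $\mcw$, with an admissible local isometry $\Psi:\mcw\to\tilde M'$.

If $x\in S_0$ and there is an admissible local isometry on a neighborhood $U$ of $J^+(x)$, then $x\in\mcw$. To see this, take a small open neighborhood $U_0$ of $x$ in $M$. Then $J^+(U_0)\subset U$ by compactness and the closedness of $\leq$, and $J^+(U_0)=U_0\cup I^+(U_0)$ is open. In particular $x_*\in\mcw$.

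We claim that $S_0\subset\mcw$. Suppose not. Since $S_0$ is connected, there is an open coordinate ball $B\subset S_0\cap\mcw$ with a boundary point $x\notin\mcw$. Let $\gamma$ be the normal ray of $B$ at $x$. We have $J^+(B)\subset\mcw$. Moreover $\Psi(J^+(B))\subset M'$, because every point of $J^+(B)$ lies on a causal curve from $B$ to $S_1$, whose image runs from $S_0'$ to $S_1'$. Note that $I^+(x)\subset I^+(B)$.

Call a point $q\in J^+(x)$ \emph{good} if there is an admissible local isometry $\Psi_q$ on a neighborhood $U_q$ of $q$ in $M$ which agrees with $\Psi$ on $U_q\cap I^+(x)$. Since $I^+(x)$ is dense in $J^+(x)$, the germ of $\Psi_q$ is unique, and $\Psi_q$ represents the germ at every point of $U_q\cap J^+(x)$. So the good points form an open subset of $J^+(x)$. By Lemma \ref{lm-normal}(1), all points off $\gamma$ are good.

For a compact set $K$ of good points, these germs fit together on a neighborhood of $K$. Indeed, fix a Riemannian length metric on $M$, and choose $r>0$ so that every ball of radius $3r$ centered in $K$ lies in some $U_q$. Balls are connected, so the isometries on the balls of radius $r$ centered in $K$ agree on overlaps. Therefore, if all points of $\gamma$ are good, then $x\in\mcw$, which is a contradiction. We now show that they are.

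{\bf Step 2:} We show that $x$ is good. The set $C_x=J^+(x)\cap S_1$ is closed, has non-empty interior, and is not all of $S_1$. Since $S_1\setminus\{\gamma(1)\}$ is connected, $C_x$ has a boundary point other than $\gamma(1)$. Near it we can find an open coordinate ball $B_1\subset S_1\setminus C_x$ with a boundary point $y_1\in C_x$, $y_1\neq\gamma(1)$. Then $x\leq y_1$ and $x\notin I^-(B_1)$. By the time reversed Lemma \ref{lm-normal}(1), the normal ray $\sigma$ of $B_1$ at $y_1$ starts at $x$. As $\sigma\neq\gamma$, we have $\sigma((0,1])\subset I^+(B)\subset\mcw$. In particular $\Phi=\Psi$ is a diffeomorphism near $y_1$ in $S_1$, and the time reversed Lemma \ref{lm-scat} applies to $\sigma$.

Let $\Omega\subset J^+(B)$ be the wedge at $x$ defined by the function $\rho$ of Lemma \ref{lm-normal}. It contains $I^+(x)$ near $x$, and $\dot\sigma(0)$ is inward. The null geodesic $\Psi\circ\sigma$ lies in $M'$, so $\Psi$ is regular at $x$. Fix a small $s_0>0$, and consider a light ray close to $\sigma$ which starts at $a$ and has final covector $\eta$. Its part with parameter $s\geq s_0/2$ lies in $\mcw$. The map $\Psi$ takes this part into the light ray of $M'$ with final covector $\Phi_*\eta$, and by Lemma \ref{lm-scat} that ray starts at $\Phi(a)$. So Proposition \ref{prop-corner} applies, and $x$ is good. In particular, $\Phi$ maps a neighborhood of $x$ in $S_0$ diffeomorphically onto an open subset of $S_0'$.

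{\bf Step 3:} Suppose that some point of $\gamma$ is not good, and let $p=\gamma(s_1)$ be the first one. Then $s_1>0$ and $p\notin I^+(B)$. By Lemma \ref{lm-normal}(2), the boundary of $J^+(x)$ near $p$ is the smooth null hypersurface $\{G(x,\cdot)=0\}$. Choose $t$ near $p$ as in Section \ref{sec-gauge}, decreasing along $\gamma$. Solving the eikonal equation with data $-G(x,\cdot)$ on $\{t=0\}$, we obtain an optical function $\rho_1$ such that
\[
I^+(x)\cap N=N\cap\{\rho_1>0\},\qquad J^+(x)\cap N=N\cap\{\rho_1\geq0\}.
\]
The restriction of $\Psi$ to this wedge extends across all points of $N\cap\{\rho_1=0\}$, except possibly the points $\gamma(s)$ with $s\geq s_1$. The extensions map $\gamma([0,s_1))$ to a null geodesic in the closed set $M'$, and this geodesic has a limit as $s\uparrow s_1$. Thus Proposition \ref{prop-hopf} applies, with $\gamma$ traversed backwards. If $s_1<1$, it shows that $p$ is good, a contradiction.

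If $s_1=1$, we obtain a local isometry $\hat\Psi$ on a larger wedge at $p$, for which $-\dot\gamma(1)$ is inward. It is regular at $p$ and agrees with $\Psi$ on $I^+(x)$. It equals $\Phi$ on the part of the wedge in $S_1$, since that part has not changed. Fix a small $s_0>0$. By Step 1, the germs at the points of $\gamma([0,1-s_0])$ define an admissible local isometry near this arc, and it agrees with $\hat\Psi$ near $\gamma(1-s_0)$. Consider a light ray close to $\gamma$ which has initial covector $\xi$ and ends at $b$. This isometry maps its initial part into the light ray of $M'$ with initial covector $\Phi_*\xi$. By Lemma \ref{lm-scat} and Step 2, that ray ends at $\Phi(b)$. Hence Proposition \ref{prop-corner} applies to $\hat\Psi$, and again $p$ is good. This contradiction proves the claim $S_0\subset\mcw$.

{\bf Step 4:} We now have $\mcw=J^+(S_0)=M$, and $\Psi:M\to M'$ is a local isometry which restricts to the bijection $\Phi$ on the boundary. Let $q'\in M'$, and choose a time-like geodesic $\sigma'$ from $S_0'$ to $S_1'$ through $q'$. There is exactly one geodesic $\sigma$ from $S_0$ to $S_1$ whose initial point and velocity are mapped to those of $\sigma'$. Since $\Psi\circ\sigma$ ends on $S_1'$, it is all of $\sigma'$. So $q'$ has a preimage on $\sigma$. Conversely, through any preimage of $q'$ there is a time-like geodesic from $S_0$ to $S_1$ which is mapped to $\sigma'$, and it must be $\sigma$. As $\sigma'$ is injective, the preimage is unique. Thus $\Psi$ is an isometry of $M$ onto $M'$.
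\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
For every $x\in S_0$ the set $J^+(x)\cap S_1$ is compact, so it is not all of $S_1$. Let $K$ be the compact set in the hypothesis. Since $J^-(K)\cap S_0$ is compact, there is a point $x_*\in S_0\setminus J^-(K)$. Then $M\setminus K$ is a neighborhood of $J^+(x_*)$, and Theorem \ref{thm-cone} applies.
\end{proof}

\end{document}
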